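# The singularity probability of sparse random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all $p$ below an absolute constant, the adjacency matrix of $G(n,p)$ is singular with probability $1+o(1)$ times the probability of an isolated vertex. Above the connectivity threshold this is $(1+o(1))\,n(1-p)^{n-1}$. More generally, for each fixed $s$ and small enough $p$, a minimal linear dependency among more than $s$ columns has probability at most $ne^{-(s+1-\varepsilon)np}$. We deduce the asymptotic probability that the rank is less than the number of non-isolated vertices. We also show that with high probability, at every time of the random graph process, the adjacency matrix is singular exactly when it has a zero row or two equal rows.

## 1. Introduction

A central conjecture about discrete random matrices is that singularity is almost always caused by a zero row or column, or by a repeated one, even when singularity itself is very unlikely.

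For matrices with independent Bernoulli$(p)$ entries this is now a theorem. Following Kahn, Komlós and Szemerédi [16] and Tikhomirov [23], it was proved by Litvak and Tikhomirov [18] for $C\log n/n\le p\le c$. H. Huang [12] treated $p$ near $\log n/n$, Jain, Sah and Sawhney [15] treated fixed $p<1/2$, and Hu, Song and Wu [11] treated $p=1/2$.

Much less is known for symmetric matrices. Let $A$ be the adjacency matrix of $G(n,p)$.

**The sparse case.** Building on [4], Costello and Vu [5] showed that for $c\log n/n\le p\le1/2$ and $c>1/2$, the rank of $A$ equals the number of non-isolated vertices with probability $1-O((\log\log n)^{-1/4})$. Typical dependencies at lower densities are described in [6, 7, 8].

Addario-Berry and Eslava [1] proved that $A$ is invertible with high probability at the moment the last isolated vertex disappears. They predicted that, after zero rows, the likeliest dependency is a pair of equal rows with a single one, and suggested a failure probability of $O(n^{1-2c})$.

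Basak and Rudelson [2] bounded the probability of being singular with no zero row by $O((np)^{-1/4})$, for $np\ge\log(1/p)$. They posed as an open problem, for symmetric Bernoulli matrices, to show that $\mathbb P(\text{zero row}\mid\text{singular})\to1$.

**The dense case.** Campos, Jenssen, Michelen and Sahasrabudhe [3] proved a bound $e^{-cn}$ for symmetric sign matrices. Liang, Yu and Yu [17] proved such a bound for $G(n,p)$ with $p$ fixed. Two recent preprints [20] determine the singularity probability of symmetric sign matrices with a fixed bias up to a factor $e^{o(n)}$.

### Results

We solve the problem of Basak and Rudelson for all $p$ up to a constant.

**Theorem 1.** *There is an absolute constant $p_0>0$ such that, uniformly for $0<p\le p_0$, as $n\to\infty$,*
$$\mathbb P(A\text{ is singular})=(1+o(1))\,\mathbb P(G(n,p)\text{ has an isolated vertex}).$$
*If also $np-\log n\to\infty$, this equals $(1+o(1))\,n(1-p)^{n-1}$.*

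A *circuit* of a matrix is a minimal linearly dependent set of columns. Theorem 1 follows from the case $s=1$ of the next result.

**Theorem 2.** *For every integer $s\ge1$ and every $\varepsilon\in(0,1)$ there are $p_0,n_0>0$ such that, for $n\ge n_0$, $p\le p_0$ and any fixed diagonal $0/1$ matrix $D$,*
$$\mathbb P(A+D\text{ has a circuit of size greater than }s)\le n\,e^{-(s+1-\varepsilon)np}.$$

The constant $s+1$ is optimal. Indeed, take a path on $2s+1$ vertices whose odd-numbered vertices have no other neighbours. Those vertices form a circuit of $A$ of size $s+1$, and a given such path occurs with probability at least $p^{2s}(1-p)^{(s+1)n}$.

The case $s=2$ confirms the prediction of [1] for the symmetric model, with a necessary extra factor $\log^2n$. Let $\iota$ be the number of isolated vertices.

**Theorem 3.** *There is an absolute constant $p_0>0$ such that, uniformly for $\frac{\log n}{2n}\le p\le p_0$,*
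$$\mathbb P(\operatorname{rank}A<n-\iota)=(1+o(1))\,\mathbb P(A\text{ has two equal nonzero rows}).$$
*For $p=c\log n/n$ with $c>1/2$ fixed, this equals $(c^2/2+o(1))\,n^{1-2c}\log^2n$.*

Next, give the pairs of vertices independent uniform labels in $[0,1]$. Let $G_p$ consist of the pairs with label at most $p$, and let $A_p$ be its adjacency matrix. Let $\tau$ be the time at which the last isolated vertex disappears. The theorem of [1] concerns the single time $\tau$. We describe the whole process.

**Theorem 4.** *With probability $1-o(1)$, the following hold.*

1. *For every $p\in[0,1]$, the matrix $A_p$ is singular if and only if it has a zero row or two equal rows.*
2. *The matrix $A_p$ is invertible for every $p\in[\tau,\,1-\log n/n]$.*

All four theorems rest on an estimate over finite fields.

**Theorem 5.** *For every $K\ge1$ there are $L\ge1$ and $p_0,d_0>0$ with the following property. Let $d_0/n\le p\le p_0$, let $q$ be a prime with $e^{np}\le q\le e^{Knp}$, and let $F$ be a fixed symmetric matrix over $\mathbb F_q$. With probability at least $1-4/q$, every vector in the kernel of $A+F$ over $\mathbb F_q$ has at most $L/p$ nonzero entries.*

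Our constants $p_0$ are small, and we do not settle Theorem 1 for $p_0<p<1/2$. Beyond elementary facts, the proofs use only Kneser's theorem and the Bogolyubov–Ruzsa lemma. The one exception is that Theorem 4 uses [17] for $p$ bounded away from $0$ and $1$.

### Method

As in the work of J. Huang [13] and Mészáros [19] on regular graphs, we count kernel vectors modulo a prime $q$. We need $q$ much larger than $e^{np}$. The expected size of the kernel is then enormous, because $k$ zero rows have probability about $e^{-knp}$ and contribute $q^k$ vectors.

We therefore truncate. Split the vertices into five parts, and view $K_5$ as a pentagon together with a pentagram.

- The pentagon blocks are restricted to have no large submatrix with too few ones. This gives a mean-square bound for their Fourier transforms (Section 3).
- The pentagram blocks are left unconditioned and give pointwise Fourier decay. The frequencies with little decay are classified in Section 4.
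- Together these make the non-sparse frequencies superexponentially small (Section 5). That leaves room to remove the sparse kernel vectors with a Selberg-type sieve weight (Section 6).

Comparing a symmetric matrix with an independent off-diagonal block is an idea from [3]. Section 3 adapts the row-exchange argument of [16], used for large corank in [14]. The doubling dichotomy in Section 4 is inspired by Tao and Vu [22].

## 2. Conventions and tools

Sections 2–6 prove Theorem 5. Put $m=\lfloor n/5\rfloor$ and $d=pm$. After replacing $K$ by $6K$, we may assume
$$e^d\le q\le e^{Kd}.$$

Throughout these sections, $p$ is sufficiently small **in terms of $K$ alone**, and $d$ is sufficiently large in terms of all fixed parameters. Asymptotic notation refers to $d\to\infty$. Implied constants may depend on $K$ and on the fixed parameters of the argument at hand, but never on $n,p,q,F$. A quantity is $e^{-\omega(m)}$ if, for each fixed $\lambda$, it is at most $e^{-\lambda m}$ once $d$ is large. We often use
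$$q\le q^{1/p}\le e^{Km},\qquad 1/p=o(m).$$

For $t\in\mathbb F_q$ let $e_q(t)=e^{2\pi it/q}$ and
$$\psi(t)=1-\operatorname{Re}e_q(t)=\tfrac12|1-e_q(t)|^2.$$
The function $\sqrt\psi$ is even and subadditive. Since $|1-p+pe_q(t)|^2=1-2p(1-p)\psi(t)$, we have
$$e^{-2p\psi(t)}\le|1-p+pe_q(t)|\le e^{-p\psi(t)/2}.\tag{1}$$

A *Bernoulli* vector or matrix has independent Bernoulli$(p)$ entries. For $R\ge100$, call an $m\times m$ zero–one matrix *$R$-dense* if every $a\times a'$ submatrix with $paa'\ge Rm$ contains at least $paa'/2$ ones. By Chernoff's bound, an $m\times m$ Bernoulli matrix $X$ satisfies
$$\mathbb P(X\text{ is not }R\text{-dense})\le4^me^{-Rm/8}\le e^{-Rm/10}.\tag{2}$$

A *pivot* of a matrix $M$ is a pair $(I,J)$ of row and column sets such that $M_{I,J}$ is invertible and $|I|=|J|=\operatorname{rank}M$.

**Lemma 2.1.** *Let $X$ be a Bernoulli matrix of any shape, and fix $F,I,J$. The probability that $(I,J)$ is a pivot of $X+F$ over $\mathbb F_q$ and $X_{I^c,J^c}$ has at least $u$ ones is at most $p^u$.*

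*Proof.* If $(I,J)$ is a pivot of $M$, then $M_{I^c,J^c}=M_{I^c,J}M_{I,J}^{-1}M_{I,J^c}$. So the other entries of $X$ leave at most one possibility for $X_{I^c,J^c}$. A given pattern with at least $u$ ones has probability at most $p^u$. ∎

We use two standard results about finite abelian groups.

**Kneser's theorem.** If $H$ is the stabiliser of the $r$-fold sumset $r\mathcal A$ of a nonempty set $\mathcal A$, then $|r\mathcal A|\ge r|\mathcal A+H|-(r-1)|H|$.

**Bogolyubov–Ruzsa lemma** ([9]; see [21, Theorem 1.1]). If $\mathcal A$ is nonempty and $|\mathcal A+\mathcal A|\le\Delta|\mathcal A|$, then $2\mathcal A-2\mathcal A$ contains a set
$$P=u_0+H+\{n_1u_1+\dots+n_ru_r:\ n_i\in\mathbb Z,\ |n_i|\le N_i\}$$
with $H$ a subgroup, $r\le r(\Delta)$, and $|P|\ge c(\Delta)|\mathcal A|$, where $c(\Delta)>0$. Such a set is called a coset progression of rank $r$.

## 3. A corank moment for one block

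**Proposition 3.1.** *Fix $R\ge100$. Let $X$ be an $m\times m$ Bernoulli matrix, and let $F\in\mathbb F_q^{m\times m}$ be any fixed matrix. Then*
$$\mathbb E\Big[\mathbf 1_{\{X\text{ is }R\text{-dense}\}}\;q^{2\operatorname{corank}(X+F)}\Big]\le e^{O(m)}.$$

Call a zero–one vector *heavy* if it has at least $d/2$ ones. Let $b=\lfloor d/300\rfloor$, so that $b\ge d/400$. We compare heavy rows with the random vector
$$Y=\sum_{l=1}^b(\mathbf e_{i_l}-\mathbf e_{j_l})\in\mathbb F_q^m,$$
where the $\mathbf e_i$ are the standard basis vectors and all indices are independent and uniform in $[m]$.

For $y\in\mathbb F_q^m$ and a subspace $W\le\mathbb F_q^m$, put
$$\sigma(y)=\Big|\frac1m\sum_je_q(y_j)\Big|,\qquad\rho_1(W)=\mathbb E_{y\in W}\,\sigma(y)^{2b},\qquad\rho_2(W)=\mathbb E_{y\in W}\,\sigma(y)^{4b}.$$
Then $\rho_2\le\rho_1$, and Fourier inversion gives $\rho_1(W)=\mathbb P(Y\in W^\perp)$.

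**Lemma 3.2.**

(a) *For a Bernoulli vector $x\in\{0,1\}^m$, any subspace $W$ and any $f\in\mathbb F_q^m$,*
$$\mathbb P(x\text{ is heavy and }x+f\in W^\perp)\le2\rho_2(W)+2q^{-4}.$$

(b) *There is $\delta=\delta(K)\in(0,1/2)$ such that $\mathbb P(Y\in U)\le q^{-5}$ for every subspace $U$ with $\dim U\le\delta m$.*

*Proof.* (a) Let $\Phi(y)=\mathbb E[e_q(x\cdot y)\mathbf 1_{\{x\text{ heavy}\}}]$. The probability in question is at most $\mathbb E_{y\in W}|\Phi(y)|$. Put $\theta=\max(\sigma(y),\sqrt p)$. Since $p^{2b}\le q^{-4}$ and $4b\le d/56$, it suffices to show that $|\Phi(y)|\le2\theta^{d/56}$.

Suppose $\theta\ge e^{-6}$. Then $\log(1/\theta)\le7(1-\theta)$. By (1) and Chernoff's bound,
$$|\Phi(y)|\le e^{-d(1-\sigma(y))/2}+e^{-d/8}\le2e^{-d(1-\theta)/8}\le2\theta^{d/56}.$$

Suppose $\theta<e^{-6}$. The number $\Phi(y)$ is the sum of the coefficients of degree at least $d/2$ in
$$\Pi(\zeta)=\prod_j\big(1-p+p\zeta e_q(y_j)\big).$$
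On the circle $|\zeta|=1/\theta$, the AM–GM inequality gives
$$|\Pi(\zeta)|^{2/m}\le1+2p\sigma(y)/\theta+p^2/\theta^2\le1+3p.$$
By Cauchy's estimate, $|\Phi(y)|\le2e^{3d/2}\theta^{d/2}\le2\theta^{d/4}$.

(b) Choose $I\subseteq[m]$ of size $\dim U$ such that the elements of $U$ are determined by their coordinates in $I$. The probability that at least $b/2$ of the $i_l$ lie in $I$ is at most $(4\delta)^{b/2}$.

Otherwise, condition on all the $j_l$, on which of the $i_l$ lie in $I$, and on the values of those $i_l$. This determines $Y$ on $I$. Since $b<q$, the event $Y\in U$ now prescribes the multiset of the remaining $\ell>b/2$ indices. Its conditional probability is at most $\ell!\,(2/m)^\ell\le p^{b/2}$.

Finally, $(4\delta)^{b/2}+p^{b/2}\le q^{-5}$ when $\delta$ and $p$ are small in terms of $K$. ∎

The next lemma is a standard compression argument; compare [10].

**Lemma 3.3.** *Let $E$ be a finite abelian group of odd order. Let $\mathcal A\subseteq\{0,\dots,q-1\}^h\times E$ satisfy $|\mathcal A|\ge2^{h+1}q^{h/2}|E|$. Then, in $\mathbb Z^h\times E$,*
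$$|\mathcal A+\mathcal A|\ge2^{h/2-1}|\mathcal A|.$$

*Proof.* Choose one of the $h$ integer directions. Replace each fibre of $\mathcal A$ in that direction by the initial segment of $\{0,1,\dots\}$ of the same size. This does not increase $|\mathcal A+\mathcal A|$, because nonempty sets of integers satisfy $|S+S'|\ge|S|+|S'|-1$, with equality for initial segments. Any step that changes $\mathcal A$ decreases the sum of all its integer coordinates. So we may assume that $\mathcal A$ is closed under decreasing a positive coordinate by one.

For $(x,g)\in\mathcal A$ and $\epsilon\in\{0,1\}^h$ supported in $\operatorname{supp}x$, the points $(2x-\epsilon,2g)$ lie in $\mathcal A+\mathcal A$, and they are all distinct. At most $2^hq^{h/2}|E|\le|\mathcal A|/2$ points of $\mathcal A$ have $|\operatorname{supp}x|\le h/2$. The bound follows. ∎

Set
$$\Lambda=1600K/\delta,\qquad\kappa=1/(100\Lambda).$$
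The *support* of a subspace is the union of the supports of its vectors. Call a $k$-dimensional subspace $W\le\mathbb F_q^m$ *spread* if each of its subspaces of dimension at least $k/2$ has support of size greater than $m/2$.

**Lemma 3.4.** *Let $W$ be spread of dimension $k$, where $1/p\le k\le\kappa m$. If $\rho_2(W)\ge q^{-4}$, then*
$$\rho_2(W)\le2e^{-\Lambda bk/m}\rho_1(W).$$

*Proof.* Let $t=\Lambda k/m\le1/100$, and write $W(t)=\{y\in W:1-\sigma(y)^2\le t\}$. We have
$$1-\sigma(y)^2=m^{-2}\sum_{i,j}\psi(y_i-y_j),$$
so $W(t)+W(t)\subseteq W(4t)$.

Vectors outside $W(t)$ contribute at most $e^{-bt}\rho_1(W)$ to $\rho_2(W)$. It therefore suffices to prove
$$|W(t)|\le\tfrac12q^k\rho_2(W).\tag{3}$$
This is clear if $|W(t)|\le q^{k-5}$, so assume otherwise.

Let $h=\lfloor k/3\rfloor$. Choose functionals $\phi_1,\dots,\phi_h$ successively at random, as follows. Put $W_l=W\cap\bigcap_{l'<l}\ker\phi_{l'}$. Let $\phi_l(y)=y_i-y_j$, where $(i,j)$ is uniform among the ordered pairs for which this functional is not identically zero on $W_l$.

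At least $m^2/2$ pairs are always available. If not, some set of more than $m/2$ coordinates would agree identically on $W_l$. The vectors of $W_l$ vanishing on that set would form a subspace of dimension at least $k-h$ with support smaller than $m/2$. This is impossible because $W$ is spread.

Call a residue *small* if it has a representative in $(-q/4,q/4)$. All other residues have $\psi\ge1$. So for each $y\in W(t)$, the value $\phi_l(y)$ is small with conditional probability at least $1-2t\ge0.98$. Hence for some choice of the functionals, the set
$$\mathcal A=\{y\in W(t):\phi_1(y),\dots,\phi_h(y)\text{ are small}\}$$
has size at least $0.98^h|W(t)|$. As $k$ and $q$ are large, this is at least $2^{h+1}q^{k-h/2}$.

The $\phi_l$ are linearly independent on $W$, so they extend to coordinates $W\cong\mathbb F_q^h\times\mathbb F_q^{k-h}$. Sums of two small residues do not wrap around. We may therefore lift the first $h$ coordinates to $\mathbb Z$, translate, and apply Lemma 3.3. This gives
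$$|W(4t)|\ge\tfrac12(0.98\sqrt2)^h|W(t)|\ge e^{k/10}|W(t)|.$$
On $W(4t)$ we have $\sigma^{4b}\ge e^{-16bt}\ge e^{-\Lambda pk}$. Therefore
$$q^k\rho_2(W)\ge e^{k/10-\Lambda pk}|W(t)|\ge2|W(t)|,$$
which is (3). ∎

*Proof of Proposition 3.1.* Let $W=\ker(X+F)$, so that the rows of $X+F$ span $W^\perp$. Coranks below $4R/p$ contribute at most $q^{8R/p}=e^{O(m)}$. It suffices to show, for each $k\ge4R/p$, that
$$\mathbb P(X\text{ is }R\text{-dense},\ \dim W=k)\le e^{O(m)}q^{-2k}.$$
An $R$-dense matrix has fewer than $R/p\le k/4$ rows that are not heavy. We split the event into four cases.

*Case 1: $k>\kappa m$.* The block complementary to a pivot is $k\times k$, and $pk^2\ge Rm$. By denseness it has at least $pk^2/2\ge\kappa dk/2$ ones. By Lemma 2.1, this case has probability at most $4^mp^{\kappa dk/2}\le4^mq^{-2k}$.

*Case 2: $W$ is not spread.* Then some set of at most $m/2$ columns has nullity at least $k/2$. In the submatrix formed by these columns, the block complementary to a pivot has at least $m/2$ rows and at least $k/2$ columns. So it has at least $dk/8$ ones. This case has probability at most $8^mp^{dk/8}\le8^mq^{-2k}$.

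*Case 3: $\rho_2(W)<q^{-4}$.* Some $m-k$ rows of $X+F$ span $W^\perp$, and at least $k/2$ of the other rows of $X$ are heavy. Fix these two index sets and condition on the spanning rows, which determine $W$. By Lemma 3.2(a), this case has probability at most $3^m(4q^{-4})^{k/2}\le6^mq^{-2k}$.

*Case 4: $k\le\kappa m$, $W$ is spread, and $\rho_2(W)\ge q^{-4}$.* Fix such a subspace $W$. Let $E_W$ be the event that $X$ is $R$-dense and $\ker(X+F)=W$.

Let $h=\lfloor\delta m\rfloor$, and let $Y_1,\dots,Y_h$ be independent copies of $Y$, independent of $X$. By Lemma 3.2(b), they are linearly independent elements of $W^\perp$ with probability at least
$$(\rho_1(W)-q^{-5})^h\ge(\rho_1(W)/2)^h.$$
If this happens and $E_W$ holds, extend them to a basis of $W^\perp$ using rows of $X+F$. This leaves $h+k$ row indices unused, and at least $h$ of these index heavy rows of $X$.

For $I\subseteq[m]$, let $U_I$ be the span of $Y_1,\dots,Y_h$ and the rows of $X+F$ outside $I$. The rows in $I$ are independent of $U_I$. So Lemma 3.2(a) gives
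$$\mathbb P(E_W)\,(\rho_1(W)/2)^h\le\sum_{|I|=h}(4\rho_2(W))^h\;\mathbb P(U_I=W^\perp).$$
For fixed $I$, the events $\{U_I=W^\perp\}$ are disjoint as $W$ varies. Summing over the subspaces $W$ of this case and using Lemma 3.4, we get
$$\sum_W\mathbb P(E_W)\le2^m\big(16e^{-\Lambda bk/m}\big)^h\le32^me^{-\Lambda\delta dk/800}\le32^mq^{-2k}.\qquad∎$$

## 4. Frequencies of low energy

Let $\Gamma=\mathbb F_q^2$, equipped with the nondegenerate symmetric form
$$B\big((v,w),(v',w')\big)=vw'+wv'.$$
In Sections 4 and 5, the symbol $\perp$ refers to $B$. For $x,y\in\Gamma^m$ and an $m\times m$ matrix $M$, put
$$\chi_{x,y}(M)=e_q\Big(\sum_{i,j}M_{ij}B(x_i,y_j)\Big),\qquad\mathcal E(x,y)=p\sum_{i,j}\psi\big(B(x_i,y_j)\big).$$
We call $\mathcal E$ the *energy*. Summing first over $x$ gives
$$\sum_{x,y}\chi_{x,y}(M)=q^{2m+2\operatorname{corank}M}.\tag{4}$$
Let $\mathcal N(T)=\{(x,y):\mathcal E(x,y)\le Tm\}$.

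**Lemma 4.1.** *For fixed $T\ge1$, we have $|\mathcal N(T)|\le e^{O(m)}q^{2m}$.*

*Proof.* Take $R=100T$ and $f(x,y)=\mathbb E[\mathbf 1_{\{X\text{ is }R\text{-dense}\}}\chi_{x,y}(X)]$. By (1) and (2), on $\mathcal N(T)$ we have
$$|f|\ge e^{-2Tm}-e^{-10Tm}\ge e^{-3Tm}.$$
Let $X'$ be an independent copy of $X$. By (4), and Proposition 3.1 applied conditionally on $X'$,
$$\sum_{x,y}|f(x,y)|^2=q^{2m}\,\mathbb E\big[\mathbf 1_{\{X,X'\text{ are }R\text{-dense}\}}\,q^{2\operatorname{corank}(X-X')}\big]\le e^{O(m)}q^{2m}.\qquad∎$$

Let $H\le\Gamma$ be a subspace. Say that $x\in\Gamma^m$ has *type $H$* if all but at most $m/200$ of its entries lie in $H$, and every proper subspace of $H$ contains fewer than $m/2$ of its entries. A vector has at most one type, since the intersection of two types contains more than half of its entries. Call $(x,y)$ *structured* if, for some $H$, the vector $x$ has type $H$ and $y$ has type $H^\perp$.

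**Proposition 4.2.** *For fixed $T\ge1$, the number of unstructured pairs in $\mathcal N(T)$ is $e^{-\omega(m)}q^{2m}$.*

*Proof.* Fix $\lambda>0$. We show that the number is at most $3e^{-\lambda m}q^{2m}$ for large $d$. Put $t=2T$ and
$$Q_y(u)=p\sum_j\psi(B(u,y_j)),\qquad\mathcal L_y(s)=\{u\in\Gamma:Q_y(u)\le s\}.$$
Then $\mathcal E(x,y)=\sum_iQ_y(x_i)$, and $\sqrt{Q_y}$ is even and subadditive.

Let $\Delta>1$ be a large constant. Call $y$ *expanding* if $|\mathcal L_y(\ell t)|>\Delta^\ell|\mathcal L_y(t)|$ for some integer $\ell\ge1$.

*Step 1: expanding $y$.* Fix such a $y$ and the least such $\ell$. Since $Q_y\le2d$, we have $\ell\le m$. Put $a=\lceil m/(2\ell)\rceil$, so that $m/2\le a\ell\le3m/2$.

If $(x,y)\in\mathcal N(T)$, then at least $m/2$ entries of $x$ lie in $\mathcal L_y(t)$. Let $I$ be a set of $a$ such indices. Replacing the entries in $I$ by arbitrary elements of $\mathcal L_y(\ell t)$ keeps the energy at most $4Tm$. So for each fixed $I$, the number of these $x$ is at most $\Delta^{-a\ell}\,|\{x':(x',y)\in\mathcal N(4T)\}|$.

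Summing over $I$ and $y$, the number of pairs with $y$ expanding is at most $2^m\Delta^{-m/2}|\mathcal N(4T)|$. By Lemma 4.1, we can fix $\Delta=\Delta(K,T,\lambda)$ so that this is at most $e^{-\lambda m}q^{2m}$.

*Step 2: a progression for each remaining $y$.* Let $y$ be non-expanding and put $\mathcal A=\mathcal L_y(t)$. Then $|\mathcal A+\mathcal A|\le|\mathcal L_y(4t)|\le\Delta^4|\mathcal A|$. By the Bogolyubov–Ruzsa lemma, we can assign to $y$ a coset progression $P\subseteq\mathcal L_y(16t)$ of rank $O(1)$ with $|\mathcal A|=O(|P|)$.

The group $\Gamma$ has $q+3$ subgroups, and the lengths $N_i$ may be taken at most $q$. So there are only $q^{O(1)}=e^{O(m)}$ possibilities for $P$.

For $(x,y)\in\mathcal N(T)$, the positive integers $\ell_i=\lfloor Q_y(x_i)/t\rfloor+1$ have sum at most $2m$, and $x_i\in\mathcal L_y(\ell_it)$. Therefore
$$|\{x:(x,y)\in\mathcal N(T)\}|\le4^m\Delta^{2m}|\mathcal A|^m\le e^{O(m)}|P|^m.\tag{5}$$

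*Step 3: the vectors $y$ assigned to a given $P$.* Define
$$\|u\|^2=\mathbb E_{u'\in P}\,\psi(B(u',u)),\qquad\mathcal B(s)=\{u\in\Gamma:\|u\|\le s\},\qquad\nu=2q^2/|P|\ge1.$$
If $u\in\mathcal B(1/2)$, then $|\mathbb E_{u'\in P}\,e_q(B(u',u))|\ge3/4$. Parseval's identity therefore gives $|\mathcal B(1/2)|\le\nu$.

Since $P\subseteq\mathcal L_y(16t)$, we have $\sum_j\|y_j\|^2\le16t/p$. Put $\eta=d^{-1/4}$. Then at most $64t/p$ entries of $y$ lie outside $\mathcal B(1/2)$, and $O(\eta^2m)$ entries lie outside $\mathcal B(\eta)$.

We claim that there is a family of at most $q^2$ subsets of $\Gamma$, depending only on $P$ and each of size $O(\eta\nu)$, with the following property. Every $(x,y)\in\mathcal N(T)$ with $y$ assigned to $P$ satisfies one of:

- **(i)** some set of the family contains at least $m/2$ entries of $y$;
- **(ii)** for some subspace $H$, all but $O(\eta^2m)$ entries of $x$ lie in $H$, and all but $O(\eta^2m)$ entries of $y$ lie in $H^\perp$.

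To prove the claim, let $r=\lfloor1/(2\eta)\rfloor$. The $r$-fold sumset $r\mathcal B(\eta)$ is contained in $\mathcal B(1/2)$. Write its stabiliser as $H^\perp$. The sumset contains $0$, so it contains $H^\perp$, and $|H^\perp|\le\nu$.

Suppose first that $\mathcal B(\eta)\not\subseteq H^\perp$. Then $|\mathcal B(\eta)+H^\perp|\ge2|H^\perp|$, and Kneser's theorem gives $\nu\ge r|\mathcal B(\eta)|/2$. So (i) holds with the single set $\mathcal B(\eta)$.

Now suppose that $\mathcal B(\eta)\subseteq H^\perp$. Then all but $O(\eta^2m)$ entries of $y$ lie in $H^\perp$. Take as the family the sets
$$\mathcal B_u=\{u'\in H^\perp:\psi(B(u,u'))\le4\eta^2\},\qquad u\in\Gamma\setminus H.$$
For such $u$, the functional $B(u,\cdot)$ is nonzero on $H^\perp$. Hence $|\mathcal B_u|=O(\eta+1/q)\,|H^\perp|=O(\eta\nu)$.

If $\mathcal L_y(\sqrt d)\subseteq H$, then at most $Tm/\sqrt d$ entries of $x$ lie outside $H$, and (ii) holds. Otherwise some $u\notin H$ satisfies $\sum_j\psi(B(u,y_j))\le\sqrt d/p=\eta^2m$. By Markov's inequality, $\mathcal B_u$ then contains at least $3m/4-O(\eta^2m)$ entries of $y$, and (i) holds. This proves the claim.

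*Step 4: counting.* Fix $P$. In case (i), assign each entry of $y$ to the set from the family, to $\mathcal B(1/2)$, or to $\Gamma$. At least $m/2$ entries go to the first class and at most $64t/p$ to the last. So the number of such $y$ is at most
$$q^2\cdot3^m\cdot q^{128t/p}\cdot O(\eta)^{m/2}\,\nu^m=e^{O(m)}\eta^{m/2}\nu^m.$$
Multiplying by (5) and summing over $P$ gives at most $e^{O(m)}\eta^{m/2}q^{2m}$ pairs.

Suppose (ii) holds and the pair is unstructured. Then at least $m/2$ entries of $x$ lie in a proper subspace of $H$, or at least $m/2$ entries of $y$ lie in a proper subspace of $H^\perp$. Since $|H||H^\perp|=q^2$, there are at most $e^{O(m)}q^{2m-m/2+O(\eta^2m)}$ such pairs.

As $d\to\infty$, we have $\eta\to0$ and $q\to\infty$. So both counts are eventually at most $e^{-\lambda m}q^{2m}$. ∎

## 5. The non-sparse frequencies

From now on $M=A+F$ over $\mathbb F_q$, with $F$ symmetric. Fix disjoint sets $V_a\subseteq[n]$ of size $m$, indexed by $a\in\mathbb Z/5$. Let $X_a=A_{V_a,V_{a+1}}$, and let $\mathcal G$ be the event that all five blocks $X_a$ are $100$-dense. By (2),
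$$\mathbb P(\mathcal G^c)\le5e^{-10m}.$$

Let $\mathcal S$ be the set of vectors in $\mathbb F_q^n$ with at most $n/100$ nonzero entries, and put
$$\mathfrak m=q^{-n}\sum_{v,w\notin\mathcal S}e_q(w^{\mathsf T}Mv).$$

**Proposition 5.1.** *Fix $L\ge1$. Uniformly over sets $S\subseteq[n]$ with $|S|\le L/p$, and over functions $g$ of the rows of $A$ indexed by $S$ with $|g|\le1$,*
$$|\mathbb E[g\,\mathbf 1_{\mathcal G}\,\mathfrak m]|\le e^{-\omega(m)}.$$

*Proof.* The trace of a product of five matrices is at most the product of their Hilbert–Schmidt norms. So nonnegative functions $\varphi_a$ on $\Gamma^m\times\Gamma^m$ satisfy
$$\sum_{z^0,\dots,z^4}\ \prod_a\varphi_a(z^a,z^{a+1})\le\prod_a\|\varphi_a\|_2.\tag{6}$$
The same holds with $a+2$ in place of $a+1$.

Put $z_i=(v_i,w_i)\in\Gamma$ and $z^a=(z_i)_{i\in V_a}$. Then
$$w^{\mathsf T}Mv=w^{\mathsf T}Fv+\sum_{i<j}A_{ij}B(z_i,z_j).$$
Let $\mathbb E_S$ denote expectation conditional on the rows indexed by $S$. Define
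$$f_a(x,y)=\mathbb E_S\big[\mathbf 1_{\{X_a\text{ is }100\text{-dense}\}}\chi_{x,y}(X_a)\big],\qquad\mathcal E(z)=\sum_a\mathcal E(z^a,z^{a+2}).$$
The event $\mathcal G$ does not involve the blocks $V_a\times V_{a+2}$, and the conditioning fixes at most $|S|n$ of their entries. Applying (1) to their other entries gives
$$\big|\mathbb E_S[\mathbf 1_{\mathcal G}\,e_q(w^{\mathsf T}Mv)]\big|\le e^{Ln}\,e^{-\mathcal E(z)/2}\prod_a|f_a(z^a,z^{a+1})|.\tag{7}$$
When we sum over $z$, the at most four indices outside $\bigcup_aV_a$ contribute a factor of at most $q^8=e^{O(m)}$. Fix $T\ge1$ and split the sum according to whether $\mathcal E(z)>Tm$.

*High energy.* Let $X_a'$ be a conditionally independent copy of $X_a$. Let $X_a''$ be $X'_a$ with its rows and columns indexed by $S$ replaced by zeros. Then $X_a''$ is independent of $X_a$, and $\operatorname{rank}(X_a'-X_a'')\le|S|$. By (4) and Proposition 3.1,
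$$\mathbb E\|f_a\|_2^2\le q^{2m+2|S|}\,\mathbb E\big[\mathbf 1_{\{X_a\text{ is }100\text{-dense}\}}\,q^{2\operatorname{corank}(X_a-X_a'')}\big]\le e^{O(m)}q^{2m}.$$
The five random functions $f_a$ depend on disjoint sets of entries, so they are independent. Thus $\mathbb E\prod_a\|f_a\|_2\le e^{O(m)}q^{5m}$.

By (6) and (7), the terms with $\mathcal E(z)>Tm$ contribute at most $e^{Cm-Tm/2}$ to $|\mathbb E[g\mathbf 1_{\mathcal G}\mathfrak m]|$. Here $C$ depends only on $K$ and $L$.

*Low energy.* If $\mathcal E(z)\le Tm$, then all five pairs $(z^a,z^{a+2})$ lie in $\mathcal N(T)$. Suppose all five are structured. Then each $z^a$ has a unique type $H_a$, and $H_{a+2}=H_a^\perp$. Since five is odd, all the $H_a$ equal a single subspace $H$ with $H=H^\perp$.

As $q$ is odd and $B((s,s'),(s,s'))=2ss'$, this $H$ is a coordinate axis of $\Gamma$. So $v$ or $w$ has at most $5m/200+4\le n/100$ nonzero entries. Such terms do not occur in $\mathfrak m$.

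Hence one of the five pairs is unstructured. Apply (6) to indicator functions, and use Lemma 4.1 and Proposition 4.2. The number of low-energy terms in $\mathfrak m$ is then $e^{-\omega(m)}q^{5m}$. Each has modulus $q^{-n}\le q^{-5m}$.

The total is at most $e^{Cm-Tm/2}+e^{-\omega(m)}$. Since $T$ is arbitrary, the proposition follows. ∎

## 6. Sieving out sparse kernel vectors

Let $Z=|\ker M\cap\mathcal S|$.

**Lemma 6.1.**

(a) *There is $C_1=C_1(K)>0$ such that $\mathbb E[\mathbf 1_{\mathcal G}Z^2]\le e^{C_1n}$.*

(b) *There is an absolute constant $C_2$ such that, for each fixed $L\ge1$, the probability that $\ker M$ contains a vector with support size in $(L/p,\,n/100]$ is at most $(C_2/L)^{n/4}$.*

*Proof.* For any $S\subseteq[n]$, the block $A_{S^c,S}$ is a Bernoulli matrix.

(a) Let $k_S$ be the nullity of $M_{S^c,S}$. Then $Z\le\sum_{|S|\le n/100}q^{k_S}$. By Cauchy–Schwarz, it suffices to show that $\mathbb E[\mathbf 1_{\mathcal G}q^{2k_S}]\le e^{O(n)}$ for each such $S$.

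Values $k_S<2000/p$ contribute $e^{O(n)}$. Suppose $k_S=k\ge2000/p$, and let $(I,J)$ be a pivot of $M_{S^c,S}$. The $k$ columns in $S\setminus J$ include at least $k/10$ from a single part $V_a$. The rows in $S^c\setminus I$ include at least $m-n/50\ge m/2$ from $V_{a+1}$. On $\mathcal G$, the block of $A$ complementary to the pivot therefore has at least $dk/40$ ones. By Lemma 2.1,
$$\mathbb P(\mathcal G,\ k_S=k)\le2^np^{dk/40}\le2^nq^{-2k}.$$
Summing over $k$ proves (a).

(b) Let $v$ have at least $L/p$ nonzero entries, and let $x$ be a Bernoulli vector. Fourier inversion, (1) and Hölder's inequality give, for any $c\in\mathbb F_q$,
$$\mathbb P(x\cdot v=c)\le\frac1q\sum_{\xi\in\mathbb F_q}e^{-L\psi(\xi)/2}\le\frac{C}{\sqrt L}.$$
Here $C$ is absolute, provided $q\ge\sqrt L$.

Suppose a kernel vector has support $S$ of size in the stated range. Some set $I\subseteq S^c$ of at most $|S|$ rows spans the row space of $M_{S^c,S}$. Fix $S$ and $I$, and condition on $M_{I,S}$. Its kernel must contain a vector with support $S$; choose one. The other rows of $M_{S^c,S}$, of which there are at least $n/2$, must all be orthogonal to this vector. A union bound over $S$ and $I$ gives probability at most $3^n(C/\sqrt L)^{n/2}$. ∎

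*Proof of Theorem 5.* Let $\mathcal H$ be the event that no kernel vector has support size in $(L/p,\,n/100]$. By Lemma 6.1(b), we can fix $L=L(K)$ so that
$$\mathbb P(\mathcal H^c)\le e^{-(C_1+1)n}.$$

For $S\subseteq[n]$, let $\mathcal K_S$ be the space of kernel vectors supported in $S$. By symmetry of $A$, it depends only on the rows of $A$ indexed by $S$. Define
$$g_S=\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}\,|\mathcal K_{S'}|^{-1/2},\qquad\Theta=\sum_{|S|\le2L/p}g_S.$$
We have $|g_S|\le2^{|S|}$. Since $2L/p=o(n)$,
$$\sum_{|S|\le2L/p}\sup|g_S|=e^{o(n)}.\tag{8}$$

We claim that $\Theta^2=1/Z$ on $\mathcal H$. On this event, every vector of $\ker M\cap\mathcal S$ has at most $L/p$ nonzero entries. Since $2L/p\le n/100$, the set $\ker M\cap\mathcal S$ is a subspace. Let $U$ be its support. A uniformly random element of this subspace has $(1-1/q)|U|$ nonzero entries on average, so $|U|\le2L/p$. In particular, $\mathcal K_U=\ker M\cap\mathcal S$.

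If $|S|\le2L/p$ and $i\in S\setminus U$, then $\mathcal K_{S'}=\mathcal K_{S'\setminus\{i\}}$ for all $S'\subseteq S$. Hence $g_S=0$. Möbius inversion now gives
$$\Theta=\sum_{S\subseteq U}g_S=|\mathcal K_U|^{-1/2}=Z^{-1/2},$$
as claimed.

Next, start from the identity
$$|\ker M|=q^{-n}\sum_{v,w\in\mathbb F_q^n}e_q(w^{\mathsf T}Mv).$$
The terms with $v\in\mathcal S$ contribute exactly $Z$. By symmetry, so do the terms with $w\in\mathcal S$. The terms with both in $\mathcal S$ contribute at most $q^{-n}|\mathcal S|^2\le q^{-n/2}$ in modulus. Hence, for every realisation of $A$,
$$|\ker M|=2Z+\mathfrak m+O(q^{-n/2}).$$

Multiply this by $\mathbf 1_{\mathcal G}\Theta^2$ and take expectations. Each term $g_Sg_{S'}$ of $\Theta^2$ depends on at most $4L/p$ rows. So (8) and Proposition 5.1 give $\mathbb E[\mathbf 1_{\mathcal G}\Theta^2\mathfrak m]=o(1)$. Using $\Theta^2\ge0$, then Cauchy–Schwarz on $\mathcal H^c$, and then Lemma 6.1(a), we obtain
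$$\begin{aligned}
\mathbb E\Big[\mathbf 1_{\mathcal G\cap\mathcal H}\frac{|\ker M|}Z\Big]
&\le\mathbb E\big[\mathbf 1_{\mathcal G}\Theta^2|\ker M|\big]
=2\,\mathbb E\big[\mathbf 1_{\mathcal G}\Theta^2Z\big]+o(1)\\
&\le2+e^{o(n)}\big(e^{C_1n}\,\mathbb P(\mathcal H^c)\big)^{1/2}+o(1)\le3.
\end{aligned}$$

Suppose $\mathcal H$ holds and some kernel vector has more than $L/p$ nonzero entries. Then $\ker M\cap\mathcal S$ is a proper subspace of $\ker M$, so $|\ker M|/Z\ge q$. The probability that such a vector exists is therefore at most
$$3/q+\mathbb P(\mathcal G^c)+\mathbb P(\mathcal H^c)\le4/q,$$
since $q\le e^{Kpm}\le e^m$. ∎

## 7. Small circuits and the proofs of Theorems 1–4

Call a nonempty vertex set $S$ a *cluster* if both of the following hold:

- no vertex outside $S$ has exactly one neighbour in $S$;
- any two vertices of $S$ are joined by a path all of whose edges meet $S$.

Over any field, and for any diagonal matrix $D$, every circuit of $A+D$ is a cluster. The first property holds because the dependency has no zero coefficient. For the second, consider the graph formed by the edges meeting $S$. The nonzero entries of any one row, within the columns $S$, lie in a single component of this graph. So the dependency restricts to a dependency on each component, and minimality applies.

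The next lemma is a first-moment count of the kind used in [6, 7].

**Lemma 7.1.** *Fix an integer $s_1\ge2$ and constants $L\ge1$ and $\varepsilon\in(0,1)$. Let $p$ be small enough, and $np$ large enough, in terms of these. With probability at least $1-ne^{-(s_1-\varepsilon)np}$, no graph $G_{p'}$ with $p'\in[p,\,p+1/n]$ has a cluster of size in $[s_1,\,L/p]$.*

*Proof.* Let $S$ be such a cluster, of size $s$. Take a minimal tree that contains $S$ and uses only edges meeting $S$. Its vertices outside $S$ have degree at least two and are pairwise non-adjacent in the tree. So the tree has $u\le2s-1$ vertices.

For given $u$, there are at most $\binom nuu^{u-2}2^u\le(2en)^u$ choices of the tree and of $S$. The tree is present at time $p+1/n$ with probability at most $(2p)^{u-1}$.

Put $\gamma(s)=s(1-2p)^s$. Independently, each vertex outside the tree has exactly one neighbour in $S$ throughout $[p,p+1/n]$ with probability at least $p\gamma(s)$. So a cluster of size $s$ occurs with probability at most
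$$n(4enp)^{2s}\exp\big(-(n-2s)\,p\,\gamma(s)\big).$$

For $s\le L/p$ we have $\gamma(s)\ge e^{-4L}s$. Hence, as $np\to\infty$, the bound is $n\exp(-(1-o(1))np\,\gamma(s))$, uniformly in $s$.

Put $s_2=4s_1e^{4L}$. The terms with $s>s_2$ sum to $O(ne^{-2s_1np})$. For $s_1\le s\le s_2$ and small $p$, we have $\gamma(s)\ge s_1-\varepsilon/2$. Adding these boundedly many terms proves the lemma. ∎

*Proof of Theorem 2.* We may assume $np\ge(\log n)/(s+1)$, since otherwise the bound exceeds one. Choose a prime $q\in[e^{(s+1)np},e^{(s+2)np}]$.

Apply Theorem 5 with $K=s+2$ and $F=D$. Then apply Lemma 7.1 with $s_1=s+1$ and with $\varepsilon/2$ in place of $\varepsilon$. Outside an event of probability at most
$$4/q+ne^{-(s+1-\varepsilon/2)np}\le ne^{-(s+1-\varepsilon)np},$$
every circuit of $A+D$ over $\mathbb F_q$ has size at most $s$.

A circuit $S$ over $\mathbb R$ is dependent modulo $q$, so it contains a circuit $S'$ over $\mathbb F_q$. Minors of order at most $s$ have modulus at most $s!<q$, so they vanish modulo $q$ only if they vanish. Thus $S'$ is dependent over $\mathbb R$. By minimality $S=S'$, and $|S|\le s$. ∎

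Below we use the second-moment inequality $\mathbb P(N>0)\ge(\mathbb EN)^2/\mathbb EN^2$.

*Proof of Theorem 1.* We have $\mu:=\mathbb E\iota=n(1-p)^{n-1}$ and $\mathbb E[\iota(\iota-1)]\le\mu^2/(1-p)$. So
$$\frac{\mu}{1+\mu/(1-p)}\le\mathbb P(\iota>0)\le\mu.\tag{9}$$
If $np\le0.9\log n$, the lower bound tends to one and we are done. Otherwise, Theorem 2 with $s=1$ and $\varepsilon=1/2$ gives
$$\mathbb P(A\text{ is singular},\ \iota=0)\le ne^{-3np/2}=o(\min(1,\mu)),$$
because $\mu\ge ne^{-1.1np}$. Together with (9), this proves the first claim. If $np-\log n\to\infty$, then $\mu\to0$, and (9) gives the second. ∎

The same proof applies when the diagonal entries are also independent Bernoulli$(p)$. Condition on the diagonal in Theorem 2, and count zero rows in place of isolated vertices. The singularity probability is again asymptotic to the probability of a zero row.

*Proof of Theorem 3.* We have $\operatorname{rank}A<n-\iota$ exactly when $A$ has a circuit of size at least two. The circuits of size two are the pairs of equal nonzero columns. By Theorem 2, larger circuits have probability at most $ne^{-5np/2}$.

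Let $N$ count the pairs of degree-one vertices with the same neighbour. Then
$$\mu_2:=\mathbb EN=\binom n2(n-2)\,p^2(1-p)^{2n-5}\ge ne^{-2.2np}.$$
Separating overlapping pairs from disjoint pairs gives
$$\mathbb E[N(N-1)]\le2np(1-p)^{n-4}\mu_2+(1-p)^{-4}\mu_2^2.$$
Thus $\mathbb P(N>0)\ge\mu_2/(1+o(1)+2\mu_2)$. For $np\ge\frac12\log n$ we have $ne^{-5np/2}=o(\min(1,\mu_2))$. This proves the first claim.

Now let $p=c\log n/n$ with $c>1/2$. Then $\mu_2\sim\frac{c^2}2n^{1-2c}\log^2n\to0$, so $\mathbb P(N>0)\sim\mu_2$. On the other hand, the probability of two equal nonzero rows is at most
$$\binom n2\Big[\big((1-p)^2+p^2\big)^{n-2}-(1-p)^{2n-4}\Big].$$
This is asymptotic to $\mu_2$, because $np^2\to0$. ∎

*Proof of Theorem 4.* Take $L$ from Theorem 5 with $K=16$. Let $p_0$ be a sufficiently small constant, and put $p_-=0.4\log n/n$. Each assertion below holds with probability $1-o(1)$.

Divide each of the intervals $[p_-,p_0]$, $[p_0,1-p_0]$ and $[1-p_0,1-p_-]$ into $n^5$ equal cells. No cell contains two edge labels. So every graph occurring in one of these intervals occurs at one of its grid points.

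*The range $p\le p_0$.* By (9), $\tau>0.9\log n/n$. In particular, $A_p$ has a zero row for all $p\le p_-$.

Apply Lemma 7.1 with $s_1=3$ and $\varepsilon=1/4$ on consecutive windows of length $1/n$. The failure probabilities sum to at most
$$\sum_{j\ge0}ne^{-2.75(0.4\log n+j)}=o(1).$$
So no $G_p$ with $p\in[p_-,p_0]$ has a cluster of size in $[3,L/p]$. The same argument with $s_1=2$ also excludes clusters of size two for $0.9\log n/n\le p\le p_0$.

At each grid point of $[p_-,p_0]$, apply Theorem 5 with $F=0$ and a prime $q\in[e^{15np},e^{16np}]$. Since $q\ge n^6$, its conclusion holds at all grid points simultaneously. If $A_p$ is singular, it therefore has a circuit modulo $q$ of size at most two. This is a zero column or a pair of equal columns. For $p\ge\tau$, neither can occur.

*The range $p_0\le p\le1-p_0$.* Theorem 1.1 of [17] applies to a real symmetric matrix with fixed diagonal whose entries above the diagonal are independent, each with largest atom at most $\beta<1$. It bounds the singularity probability by $2e^{-c_\beta n}$. Taking $\beta=1-p_0$ and a union bound over the grid, we see that $A_p$ is invertible throughout this range.

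*The range from $1-p_0$ to $1-p_-$.* Let $\bar G_p$ be the complement of $G_{1-p}$, with adjacency matrix $\bar A_p$. Apart from the convention at jump times, $(\bar G_p)$ is again a random graph process. So the statements above about clusters apply to it. With $\mathbf j$ the all-ones vector,
$$-A_{1-p}=\bar A_p+\mathrm{Id}-\mathbf j\mathbf j^{\mathsf T}.$$

At every grid point $p\in[p_-,p_0]$, each set $S$ of at most $L/p$ vertices has a vertex outside it with no $\bar G_p$-neighbour in $S$. Indeed, this fails at a given grid point with probability at most $e^{o(n)}(1-e^{-2L})^{n/2}$.

Apply Theorem 5 at the grid points as before, now with $F=\mathrm{Id}-\mathbf j\mathbf j^{\mathsf T}$. If $A_{1-p}$ is singular, there is a nonzero $v\in\mathbb F_q^n$, with support $S$ of size at most $L/p$, such that
$$(\bar A_p+\mathrm{Id})v=(\mathbf j^{\mathsf T}v)\,\mathbf j.$$
Evaluating at a vertex outside $S$ with no neighbour in $S$ shows that $\mathbf j^{\mathsf T}v=0$. So $S$ contains a circuit of $\bar A_p+\mathrm{Id}$ modulo $q$.

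This circuit is a cluster, so it has size at most two. The matrix $\bar A_p+\mathrm{Id}$ has no zero column, so the circuit is a pair of equal columns. The same two columns of $A_{1-p}$ are then equal. For $p\ge0.9\log n/n$ there is no cluster of size two, so $A_{1-p}$ is invertible. This completes the proof of part 2.

*The range from $1-p_-$ to $1$.* If $\bar G_p$ has no edges, then $A_{1-p}=\mathbf j\mathbf j^{\mathsf T}-\mathrm{Id}$ is invertible. If $\bar G_p$ has an isolated edge, then $A_{1-p}$ has two equal rows. It remains to show that one of these holds for every $p\le p_-$.

Up to time $n^{-1.6}$, no two edges of $\bar G_p$ meet, by a first-moment bound. Now let $(p_1,p_2)$ be either $(n^{-1.6},1/n)$ or $(1/n,p_-)$. Let $N$ count the edges that are present at time $p_1$ and still isolated at time $p_2$. Then
$$\mathbb EN=\binom n2p_1(1-p_2)^{2n-4}\to\infty,\qquad\mathbb E[N(N-1)]\le(1-p_2)^{-4}(\mathbb EN)^2.$$
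So $N>0$ with probability $1-o(1)$ in both cases. This completes the proof of part 1. ∎
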